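\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\DeclareMathOperator{\Lip}{Lip}
\newcommand{\Free}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\lipnorm}[1]{\left\|#1\right\|_L}
\newcommand{\set}[1]{\left\{#1\right\}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Uniqueness of the predual of Lipschitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every pointed metric space $M$, the Lipschitz-free space $\Free(M)$ is the strongly unique isometric predual of $\Lip_0(M)$. This solves the unique predual problem for Lipschitz spaces. We also show that the canonical projection is the only contractive projection of $\Lip_0(M)^{**}$ onto $\Lip_0(M)$ precisely when $L_\infty[0,1]$ is not an $\ell_\infty$-summand of $\Lip_0(M)$. Both results follow from a reduction to certain compact subsets of $M$ that are isometric to subsets of the line.
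\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a metric space with a base point $0$. The real Lipschitz functions on $M$ that vanish at $0$ form a Banach space $\Lip_0(M)$, normed by the least Lipschitz constant $\lipnorm{\cdot}$. The point evaluations span a subspace of $\Lip_0(M)^*$ whose closure is the \emph{Lipschitz-free space} $\Free(M)$, and $\Free(M)^*=\Lip_0(M)$ isometrically; see \cite{GK,WeaverBook}.

One of the first questions raised by this duality is whether $\Free(M)$ is \emph{the} predual. We call a closed subspace $Y\subset E^*$ a \emph{predual} of the Banach space $E$ if the natural map $E\to Y^*$ is a surjective isometry. The predual is \emph{strongly unique} if there is exactly one such $Y$. This holds for $L_\infty$ and fails for $\ell_1$. The general theory is surveyed in \cite{Godefroy}.

The classical criteria settle the question for some metric spaces. A space with the Radon--Nikod\'ym property is a strongly unique predual \cite{Godefroy}, and for complete $M$ this covers exactly the purely $1$-unrectifiable case \cite{AGPP}. Subsets of $\R$-trees are covered by \cite{Godard} and Grothendieck's theorem \cite{Grothendieck}. Two other standard criteria, property (X) and being separable and $L$-embedded, imply weak sequential completeness. So they cannot apply to $\Free(c_0)$, which contains $c_0$ \cite{GK}.

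Weaver \cite{Weaver} proved strong uniqueness for the space of bounded Lipschitz functions with the norm $\max(\norm{f}_\infty,\lipnorm{f})$. He derived from it the same statement for $\Lip_0(M)$ when $M$ is bounded, or complete and convex, and left the general case open. That derivation uses a lemma asserting that strong uniqueness passes to weak$^*$ closed hyperplanes. A recent example of Aliaga and Vico \cite{AV} shows that this lemma is false; we refer to their paper for the consequences for those special cases. Up to our knowledge, the problem for general $M$ has remained open.

Here we solve it: \emph{$\Free(M)$ is the strongly unique predual of $\Lip_0(M)$ for every metric space $M$} (Theorem~\ref{thm:predual}). In particular, all surjective linear isometries between Lipschitz spaces are weak$^*$ continuous, and the isometric classification problems for Lipschitz spaces and for free spaces coincide.

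The method gives more. Every predual of $E$ determines a contractive projection of $E^{**}$ onto $E$, but there may be further ones, as happens for $L_\infty[0,1]=\Lip_0([0,1])$. We show that this example is the only obstruction: \emph{the contractive projection of $\Lip_0(M)^{**}$ onto $\Lip_0(M)$ is unique if and only if $L_\infty[0,1]$ is not an $\ell_\infty$-summand of $\Lip_0(M)$} (Theorem~\ref{thm:projection}). For instance, it is unique whenever $M$ is a Banach space of dimension at least two. Such conclusions are usually drawn from strongly exposed points of the unit ball of the predual, and in this case there are none \cite{GPR}.

Our starting point is the compact reduction method of Aliaga, No\^us, Petitjean and Proch\'azka \cite{ANPP}, which builds on a lemma of Kalton \cite{Kalton}. They use Lipschitz cut-off functions to confine weakly precompact subsets of $\Free(M)$, up to small errors, to compact subsets of $M$. We apply cut-off functions to a different object, the discrepancy between pointwise limits and limits taken with respect to another predual. This discrepancy turns out to be carried by compact sets that we call \emph{cores}. A core is isometric to a subset of the line and splits off an $L_\infty$ summand, where Grothendieck's theorem applies.

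The reduction principle is stated in Section~\ref{s:Applications}, where we deduce the above results from it. It is proved in Section~\ref{s:Proof}. In Section~\ref{s:Vector} we pass to complex and vector-valued functions.

\subsection{Notation}

Scalars are real until Section~\ref{s:Vector}, and $B_X$ is the closed unit ball of a Banach space $X$. Passing to the completion does not change $\Lip_0(M)$ or $\Free(M)$, so $(M,d)$ will always be \emph{complete}. The closed ball with centre $x$ and radius $r$ is $B(x,r)$. On bounded subsets of $\Lip_0(M)$, the topology $\sigma(\Lip_0(M),\Free(M))$ is that of pointwise convergence.

For $x,y\in M$ and $\ep\geq0$ we put
\[
S_\ep(x,y)=\set{z\in M: d(x,z)+d(z,y)\leq d(x,y)+\ep}.
\]
Thus $S(x,y):=S_0(x,y)$ is the metric segment between $x$ and $y$. A \emph{chain} from $x$ to $y$ is a finite sequence $c=(z_0,\dots,z_n)$ in $M$ with $n\geq1$, $z_0=x$ and $z_n=y$. Its \emph{steps} are the pairs $(z_{j-1},z_j)$, and its \emph{segments} are the sets $S(z_{j-1},z_j)$. For a pseudometric $p$ on $M$ we write $p(c)=\sum_jp(z_{j-1},z_j)$. The \emph{excess} of $c$ is
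\[
e(c)=d(c)-d(x,y)\geq0.
\]
By the triangle inequality, all points of $c$ lie in $S_{e(c)}(x,y)$, and any string of consecutive points of $c$ has excess at most $e(c)$.

We will use three classical facts.
\begin{itemize}
\item[(F1)] If $Z^*=E_1\oplus_\infty E_2$ isometrically, then $E_1$ and $E_2$ are weak$^*$ closed and the corresponding projections are weak$^*$ continuous \cite[Theorem I.1.9]{HWW}.
\item[(F2)] For a finite measure $\mu$, the space $L_1(\mu)$ is the strongly unique predual of $L_\infty(\mu)$ (\cite{Grothendieck}; see also \cite{Godefroy}).
\item[(F3)] Let $\Psi$ be continuous and bounded below on a complete metric space $(W,\rho)$, and let $w_0\in W$. Then there is $w\in W$ such that $\Psi(w)\leq\Psi(w_0)$ and $\Psi(w')\geq\Psi(w)-\frac12\rho(w,w')$ for all $w'\in W$ (Ekeland's principle \cite{Ekeland}).
\end{itemize}

\section{Reduction to cores and applications}\label{s:Applications}

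The compact sets relevant to our problem consist of the points that no chain can avoid.

\begin{definition}
The \emph{core} $K(x,y)$ of $x,y\in M$ is the set of all $z\in M$ such that every chain from $x$ to $y$ has a segment containing $z$.
\end{definition}

The next notion lets us treat preduals and contractive projections together.

\begin{definition}
Let $\U$ be an ultrafilter on a set $I$. A \emph{generalized limit} along $\U$ is a linear map $\Lambda$ from the bounded families $(a_i)_{i\in I}$ in $\Lip_0(M)$ into $\Lip_0(M)$ that sends each constant family to its value and satisfies
\[
\lipnorm{\Lambda(a_i)}\leq\lim_\U\lipnorm{a_i}.
\]
\end{definition}

If $Y$ is a predual of $\Lip_0(M)$, the limit along $\U$ in $\sigma(\Lip_0(M),Y)$ is a generalized limit. If $P$ is a contractive projection of $\Lip_0(M)^{**}$ onto $\Lip_0(M)$, we obtain one by taking the weak$^*$ limit along $\U$ in the bidual and then applying $P$.

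The reduction principle reads as follows.

\begin{theorem}\label{thm:reduction}
Let $\Lambda$ be a generalized limit along $\U$. Let $(f_i)$ be a bounded family in $\Lip_0(M)$ that converges pointwise to $0$ along $\U$, and put $f=\Lambda(f_i)$. Then $f(x)=f(y)$ whenever $K(x,y)=\set{x,y}$.
\end{theorem}

Its proof occupies Section~\ref{s:Proof} and uses nothing from the rest of this section. We turn first to the applications.

\subsection{The structure of cores}

\begin{lemma}\label{lm:cores}
Let $x,y,z\in M$.
\begin{itemize}
\item[(i)] $K(x,y)=K(y,x)$ is a compact subset of $S(x,y)$ containing $x$ and $y$, and $d(x,\cdot)$ maps it isometrically into $\R$.
\item[(ii)] $K(x,z)\subset K(x,y)\cup K(y,z)$.
\item[(iii)] If $u,v\in K(x,y)$, then $K(u,v)=K(x,y)\cap S(u,v)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The core is symmetric and contains $x$ and $y$. It is closed, being an intersection of finite unions of segments. The chain $(x,y)$ shows that it lies in $S(x,y)$. If $u,v\in K(x,y)$, the chain $(x,u,y)$ gives $v\in S(x,u)\cup S(u,y)$. In both cases $d(u,v)=\abs{d(x,u)-d(x,v)}$. So the core is complete and isometric to a bounded subset of $\R$, hence compact.

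(ii) If a point is avoided by the segments of a chain from $x$ to $y$ and by those of a chain from $y$ to $z$, then it is avoided by the segments of their concatenation.

(iii) We may assume that $d(x,u)<d(x,v)$. Let $w\in K(u,v)$, and let $c$ be a chain from $x$ to $y$. Insert $u$ into a step of $c$ whose segment contains it. The two new segments are contained in the old one. Insert $v$ into the resulting chain in the same way. Part of the final chain joins $u$ and $v$, so one of its segments contains $w$. Therefore some segment of $c$ contains $w$, which shows that $w\in K(x,y)\cap S(u,v)$.

Conversely, let $w\in K(x,y)\cap S(u,v)$ be different from $u$ and $v$. By (i), $d(x,u)<d(x,w)<d(x,v)$, so $w$ lies neither in $S(x,u)$ nor in $S(v,y)$. Since $K(x,y)\subset K(x,u)\cup K(u,v)\cup K(v,y)$ by (ii), we get $w\in K(u,v)$.
\end{proof}

Fix $x\neq y$. Using $d(x,\cdot)$, we identify $K(x,y)$ with a compact set $\Gamma\subset[0,d(x,y)]$, equipped with Lebesgue measure. We call the measure of $\Gamma$ the \emph{length} of the core. For $f\in\Lip_0(M)$, let $\tilde f$ be the function on $[0,d(x,y)]$ that agrees with $f$ on $\Gamma$ and is affine across each gap of $\Gamma$. Its Lipschitz constant is at most $\lipnorm f$. Hence
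\[
D:\Lip_0(M)\to L_\infty(\Gamma),\qquad Df=\tilde f'|_\Gamma,
\]
is a linear contraction.

\begin{corollary}\label{c:integral}
If $f$ is as in Theorem~\ref{thm:reduction}, then $f(y)-f(x)=\int_\Gamma Df$.
\end{corollary}

\begin{proof}
The endpoints $u,v$ of a gap of $\Gamma$ satisfy $K(u,v)=\set{u,v}$ by Lemma~\ref{lm:cores}(iii). Thus $f(u)=f(v)$ by Theorem~\ref{thm:reduction}, and $\tilde f'$ vanishes off $\Gamma$.
\end{proof}

\begin{proposition}\label{prop:summand}
The operator $D$ has a linear isometric right inverse $J$ such that
\[
\Lip_0(M)=J(L_\infty(\Gamma))\oplus_\infty\ker D.
\]
\end{proposition}

\begin{proof}
For $z\in M$, let $\pi(z)$ be the largest element of $\Gamma\cap K(x,z)$. This set is compact and contains $x$. By Lemma~\ref{lm:cores}(iii), each of its elements $s$ satisfies $\Gamma\cap[0,s]=K(x,s)\subset K(x,z)$. Therefore
\begin{equation}\label{eq:gate}
\Gamma\cap K(x,z)=\Gamma\cap[0,\pi(z)],
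\end{equation}
and $\pi(s)=s$ for $s\in\Gamma$. For $w\in L_\infty(\Gamma)$, define
\[
Jw(z)=\int_{\Gamma\cap[0,\pi(z)]}w\;+\;\text{const},
\]
where the constant makes $Jw$ vanish at the base point. We claim that
\begin{equation}\label{eq:M}
\lipnorm{f+J(w-Df)}\leq\max(\lipnorm f,\norm w_\infty)
\end{equation}
for all $f\in\Lip_0(M)$ and $w\in L_\infty(\Gamma)$.

Assume that the right-hand side is at most $1$, and put $F=f+J(w-Df)$. Let $u,v\in M$ with $\pi(u)\leq\pi(v)$. If $\pi(u)=\pi(v)$, then $F(v)-F(u)=f(v)-f(u)$. Otherwise put
\[
b=\pi(v),\qquad a=\inf\big(\Gamma\cap(\pi(u),b]\big).
\]
By \eqref{eq:gate} and Lemma~\ref{lm:cores}(ii), the set $\Gamma\cap(\pi(u),b]$ is contained in $K(x,b)\setminus K(x,u)\subset K(u,b)$. Hence $a\in S(u,b)$. Likewise, $b\in K(x,v)\setminus K(x,u)\subset S(u,v)$. It follows that
\[
d(u,v)=d(u,a)+d(a,b)+d(b,v).
\]
On the other hand,
\[
F(v)-F(u)=\big(f(a)-f(u)\big)+\Big(\int_{[a,b]\cap\Gamma}w+\int_{[a,b]\setminus\Gamma}\tilde f'\Big)+\big(f(v)-f(b)\big).
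\]
The three brackets are bounded in absolute value by $d(u,a)$, $d(a,b)$ and $d(b,v)$, respectively. This proves \eqref{eq:M}.

Taking $f=0$ in \eqref{eq:M} shows that $J$ is a contraction into $\Lip_0(M)$. Since $\pi$ is the identity on $\Gamma$, we have $DJw=w$, and so $J$ is isometric. Taking $w=0$ gives $\lipnorm{f-JDf}\leq\lipnorm f$. Finally, applying \eqref{eq:M} to $f-JDf\in\ker D$ and $w=Df$ gives $\lipnorm f\leq\max(\lipnorm{f-JDf},\norm{Df}_\infty)$. So equality holds here, as required.
\end{proof}

\subsection{Uniqueness of the predual}

\begin{theorem}\label{thm:predual}
For every pointed metric space $M$, the space $\Free(M)$ is the strongly unique predual of $\Lip_0(M)$.
\end{theorem}

\begin{proof}
Let $Y$ be a predual and let $\tau=\sigma(\Lip_0(M),Y)$. Fix $x\neq y$, and take $\Gamma$, $D$ and $J$ as above. By Proposition~\ref{prop:summand} and (F1), the projection $JD$ is $\tau$-continuous and has $\tau$-closed range. The restriction of $\tau$ to this range is thus the weak$^*$ topology given by some predual of $L_\infty(\Gamma)$. By (F2), $D$ is continuous from $\tau$ to $\sigma(L_\infty(\Gamma),L_1(\Gamma))$. The same conclusion holds for the particular predual $\Free(M)$.

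Let $(f_i)$ be bounded and pointwise null along an ultrafilter $\U$, and let $f$ be its $\tau$-limit along $\U$. The two continuity statements give
\[
Df=w^*\text{-}\lim_\U Df_i=0.
\]
Hence $f(x)=f(y)$ by Corollary~\ref{c:integral}. As $x$ and $y$ were arbitrary, $f=0$.

It follows that every bounded pointwise null net is $\tau$-null. So every element of $Y$ is $\sigma(\Lip_0(M),\Free(M))$-continuous on bounded sets, and $Y\subset\Free(M)$ by the Banach--Dieudonn\'e theorem. Since $Y$ is closed and separates the points of $\Free(M)^*$, we conclude that $Y=\Free(M)$.
\end{proof}

\begin{corollary}\label{c:isometries}
Every surjective linear isometry from $\Lip_0(M)$ onto a dual space $Z^*$ is the adjoint of a linear isometry from $Z$ onto $\Free(M)$. In particular, $\Lip_0(M)$ and $\Lip_0(N)$ are linearly isometric if and only if $\Free(M)$ and $\Free(N)$ are.
\end{corollary}

\begin{proof}
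If $U$ is such an isometry, then $U^*(Z)$ is a predual of $\Lip_0(M)$, so it equals $\Free(M)$.
\end{proof}

Recall that $M$ is \emph{purely $1$-unrectifiable} if it contains no bi-Lipschitz image of a subset of $\R$ of positive measure. For compact $M$, this is equivalent to $\Free(M)$ being isometric to a dual space \cite[Theorem B]{AGPP}. Together with Corollary~\ref{c:isometries}, this gives the following.

\begin{corollary}
Let $M$ be compact. Then $\Lip_0(M)$ is linearly isometric to a second dual if and only if $M$ is purely $1$-unrectifiable.
\end{corollary}

Neither corollary has an isomorphic version. Indeed, $\Lip_0([0,1])=L_\infty$ is isomorphic to $\Lip_0(\mathbb N)=\ell_\infty$, while $L_1$ is not isomorphic to $\ell_1$.

\subsection{Uniqueness of the contractive projection}

The \emph{canonical projection} of $\Lip_0(M)^{**}$ onto $\Lip_0(M)$ is restriction to $\Free(M)$. Its kernel is $\Free(M)^\perp$.

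\begin{theorem}\label{thm:projection}
For a complete pointed metric space $M$, the following are equivalent:
\begin{itemize}
\item[(i)] the canonical projection is the only contractive projection of $\Lip_0(M)^{**}$ onto $\Lip_0(M)$;
\item[(ii)] $\Lip_0(M)$ is not linearly isometric to a space of the form $L_\infty[0,1]\oplus_\infty Z$;
\item[(iii)] every core in $M$ has length zero.
\end{itemize}
\end{theorem}

\begin{proof}
(iii)$\Rightarrow$(i) Let $P$ be a contractive projection and let $\xi\in\Free(M)^\perp$. By Goldstine's theorem, $\xi$ is the weak$^*$ limit along some ultrafilter of a bounded family $(f_i)$ in $\Lip_0(M)$. This family is pointwise null along the ultrafilter, and $P\xi$ is a generalized limit of it. Corollary~\ref{c:integral} and (iii) show that $P\xi$ is constant, hence zero. So $P$ vanishes on $\Free(M)^\perp$ and is the canonical projection.

(ii)$\Rightarrow$(iii) If $\Gamma$ has positive measure, then $L_\infty(\Gamma)$ is isometric to $L_\infty[0,1]$, and Proposition~\ref{prop:summand} applies.

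(i)$\Rightarrow$(ii) Suppose that $\Lip_0(M)=L_\infty[0,1]\oplus_\infty Z$. Being $1$-complemented in a dual space, $Z$ is $1$-complemented in $Z^{**}$. It therefore suffices to find two contractive projections of $L_\infty[0,1]^{**}$ onto $L_\infty[0,1]$. One is restriction to $L_1[0,1]$.

For another, write $L_\infty[0,1]=C(\Omega)$ with $\Omega$ compact. This space is $1$-injective, so there is a contractive projection $E:\ell_\infty(\Omega)\to C(\Omega)$. Then
\[
P\xi=E\big((\xi(\delta_\omega))_{\omega\in\Omega}\big)
\]
defines a contractive projection of $C(\Omega)^{**}$ onto $C(\Omega)$. The functional $\xi(\mu)=\sum_\omega\mu(\set\omega)$ satisfies $P\xi=1$. But it vanishes on $L_1[0,1]$, whose elements induce atomless measures on $\Omega$. So the two projections differ.
\end{proof}

\begin{corollary}\label{c:examples}
The contractive projection of $\Lip_0(M)^{**}$ onto $\Lip_0(M)$ is unique if $M\setminus\set z$ is connected for every $z\in M$. This applies to all Banach spaces and all connected complete Riemannian manifolds of dimension at least two.
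\end{corollary}

\begin{proof}
Fix $z\in M$. Declare two points of $M\setminus\set z$ equivalent if they are joined by a chain whose segments avoid $z$. The equivalence classes are open, because $z\notin S(u,v)$ whenever $d(u,v)<d(u,z)$. So there is only one class. Thus $K(x,y)=\set{x,y}$ for all $x,y\in M$.
\end{proof}

\section{Proof of Theorem~\ref{thm:reduction}}\label{s:Proof}

Fix a generalized limit $\Lambda$ along an ultrafilter $\U$. A statement holds \emph{for almost all $i$} if it holds on a set belonging to $\U$.

All our information about $\Lambda$ comes from the following inequality. The idea of controlling unknown weak$^*$ limits through intersections of balls goes back to Godefroy; see \cite{Godefroy,GKball}. Our test functions are discounted path lengths, a device also used in \cite{Bate,AGPP}.

\begin{lemma}\label{lm:chains}
Let $\lipnorm{a_i}\leq C$ for all $i$, and let $k=\Lambda(a_i)$. For $A\in\U$ put
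\[
p(u,v)=\sup_{i\in A}\abs{a_i(u)-a_i(v)}.
\]
Then, for all $x,y\in M$ and $\ep>0$,
\[
\abs{k(x)-k(y)}\leq\sup\set{p(c): c\text{ is a chain from $x$ to $y$ with }e(c)\leq\ep}.
\]
\end{lemma}

\begin{proof}
Note that $p\leq Cd$. For $t>0$ with $tC<1$, define
\[
g(z)=\inf\set{d(c)-t\,p(c): c\text{ is a chain from $x$ to $z$}}.
\]
Then $g\geq0$ and $g(x)=0$. Appending one step to a chain shows that
\[
\abs{g(u)-g(v)}\leq d(u,v)-t\,p(u,v)\qquad(u,v\in M).
\]
So $g\pm ta_i$ is $1$-Lipschitz for $i\in A$. Applying $\Lambda$ to the families $(g-g(0)\pm ta_i)_i$, we find that $g\pm tk$ is $1$-Lipschitz. Hence $g(y)+t\abs{k(x)-k(y)}\leq d(x,y)$, that is,
\[
\abs{k(x)-k(y)}\leq\sup_c\Big(p(c)-\frac{e(c)}t\Big),
\]
where $c$ runs over all chains from $x$ to $y$. If $e(c)>\ep$, the expression in brackets is at most $Cd(x,y)-(t^{-1}-C)\ep$. This is negative for small $t$, so such chains may be discarded.
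\end{proof}

We single out the pairs of points that admit no approximate intermediate points.

\begin{definition}
A pair $(x,y)$ of distinct points of $M$ is \emph{denting} if for every $\delta>0$ there is $\ep>0$ such that $S_\ep(x,y)\subset B(x,\delta)\cup B(y,\delta)$.
\end{definition}

By \cite{AG,GPPR}, these are the pairs whose normalized molecules are denting points of $B_{\Free(M)}$. We will only need the metric definition.

\begin{lemma}\label{lm:local}
Let $\lipnorm{a_i}\leq C$ for all $i$, let $k=\Lambda(a_i)$, and let $x,y\in M$.
\begin{itemize}
\item[(a)] If $(x,y)$ is denting and $\lim_\U(a_i(x)-a_i(y))=0$, then $k(x)=k(y)$.
\item[(b)] If there is $\ep>0$ such that $a_i$ vanishes on $S_\ep(x,y)$ for almost all $i$, then $k(x)=k(y)$. In particular, if $r>0$ and $a_i$ vanishes on $B(z,2r)$ for almost all $i$, then $k$ is constant on $B(z,r)$.
\item[(c)] If every $a_i$ vanishes outside $B(x,r)$ and satisfies $\norm{a_i}_\infty\leq r$, then $\abs{k(x)-k(y)}\leq(C+1)r$.
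\end{itemize}
\end{lemma}

\begin{proof}
In each case we apply Lemma~\ref{lm:chains}. Let $c=(z_0,\dots,z_n)$ denote a chain from $x$ to $y$ with $e(c)\leq\ep$.

(a) Given $0<\delta<d(x,y)/2$, choose $\ep\leq\delta$ as in the definition of a denting pair. Let $A=\set{i:\abs{a_i(x)-a_i(y)}\leq\delta}$. Some step of $c$ goes from $B(x,\delta)$ to $B(y,\delta)$, and it contributes at most $\delta+2C\delta$ to $p(c)$. This step has length at least $d(x,y)-2\delta$, so the others have total length at most $3\delta$. Therefore $\abs{k(x)-k(y)}\leq(1+5C)\delta$, and $\delta$ is arbitrarily small.

(b) Let $A$ be the set of indices for which $a_i$ vanishes on $S_\ep(x,y)$. Then $p(c)=0$. For the second assertion, observe that $S_r(z,u)\subset B(z,2r)$ when $u\in B(z,r)$.

(c) Take $A=I$, and let $j$ be the last index with $z_j\in B(x,r)$. The first $j$ steps have total length at most $r+\ep$. The next step, if there is one, contributes at most $r$ to $p(c)$, and the later ones contribute nothing. Thus $p(c)\leq C(r+\ep)+r$. Let $\ep\to0$.
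\end{proof}

The next lemma is where completeness enters. It is close to arguments of Veeorg \cite{Veeorg} that produce denting molecules, but we give a direct proof.

\begin{lemma}\label{lm:constant}
Let $k$ be a locally constant Lipschitz function on $M$ such that $k(u)=k(v)$ for every denting pair $(u,v)$. Then $k$ is constant.
\end{lemma}

\begin{proof}
Put $s(u,v)=(k(u)-k(v))/d(u,v)$ for $u\neq v$, and $s(u,u)=0$. The function $s$ is bounded. It is continuous on $M\times M$, since it vanishes near the diagonal.

Suppose that $k$ is not constant. For large $\lambda>0$, the function $\Psi=d-\lambda s$ takes a negative value. By (F3), there is a pair $(u,v)$ with $\Psi(u,v)<0$ and
\begin{equation}\label{eq:ekeland}
\Psi(u',v')\geq\Psi(u,v)-\tfrac12\big(d(u,u')+d(v,v')\big)\qquad(u',v'\in M).
\end{equation}
Then $s(u,v)>0$, so $u\neq v$ and the pair $(u,v)$ is not denting. Hence there are $\delta>0$ and points $z_n$, at distance greater than $\delta$ from both $u$ and $v$, such that
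\[
d(u,z_n)+d(z_n,v)=d(u,v)+o(1).
\]
We have
\[
s(u,v)\,d(u,v)=s(u,z_n)\,d(u,z_n)+s(z_n,v)\,d(z_n,v),
\]
so the larger of $s(u,z_n)$ and $s(z_n,v)$ is at least $s(u,v)-o(1)$. Suppose that it is $s(u,z_n)$ along a subsequence; the other case is symmetric. Then
\[
\Psi(u,z_n)\leq\Psi(u,v)-d(z_n,v)+o(1).
\]
Comparing with \eqref{eq:ekeland} gives $d(z_n,v)\to0$ along that subsequence, a contradiction.
\end{proof}

We deduce that $\Lambda$ ignores families that eventually vanish near each point. This plays the role that Kalton's lemma has in \cite{ANPP}.

\begin{lemma}\label{lm:escape}
Let $(a_i)$ be a bounded family in $\Lip_0(M)$. Suppose that every point of $M$ has a neighbourhood on which $a_i$ vanishes for almost all $i$. Then $\Lambda(a_i)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:local}(a) and (b), the function $\Lambda(a_i)$ satisfies the hypotheses of Lemma~\ref{lm:constant}. It also vanishes at the base point.
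\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We may assume that $\lipnorm{f_i}\leq1$ for all $i$, and that $x\neq y$.

\smallskip
\emph{Step 1: multiplying the limit by cut-off functions.}
For $\ep>0$, let $f_i^\ep=\max(-\ep,\min(f_i,\ep))$. If $h$ is a bounded Lipschitz function on $M$, then $hf_i^\ep\in\Lip_0(M)$ and
\begin{equation}\label{eq:product}
\lipnorm{hf_i^\ep}\leq\norm h_\infty+\ep\lipnorm h.
\end{equation}
For each $z\in M$ we have $\abs{f_i(z)}\leq\ep/2$ for almost all $i$. For these indices, $f_i^\ep=f_i$ on $B(z,\ep/2)$. Lemma~\ref{lm:escape} therefore shows that $\Lambda(f_i^\ep)=f$, and that
\[
Th:=\Lambda(hf_i^\ep)
\]
does not depend on $\ep$. The map $T$ is linear, $T1=f$, and letting $\ep\to0$ in \eqref{eq:product} gives
\begin{equation}\label{eq:T}
\lipnorm{Th}\leq\norm h_\infty.
\end{equation}
By Lemma~\ref{lm:local}(a) and (b), it has two further properties:
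\begin{itemize}
\item[(T1)] $Th(u)=Th(v)$ for every denting pair $(u,v)$;
\item[(T2)] if $h$ vanishes on $B(z,2\rho)$, then $Th$ is constant on $B(z,\rho)$.
\end{itemize}
Define $\nu(h)=Th(x)-Th(y)$. We must show that $\nu(1)=0$.

\smallskip
\emph{Step 2: $\nu$ is small near each point.}
Fix $r>0$ and put $r_x=r_y=r$. Let $h$ be Lipschitz with $\norm h_\infty\leq1$, and suppose that it vanishes outside $B(x,r)$ or outside $B(y,r)$. Choose $\ep\leq r$ with $\ep\lipnorm h\leq1$. Then \eqref{eq:product} and Lemma~\ref{lm:local}(c) give
\begin{equation}\label{eq:ends}
\abs{\nu(h)}\leq3r.
\end{equation}

Now let $z\notin\set{x,y}$. Since $z\notin K(x,y)$, there is a chain $(z_0,\dots,z_n)$ from $x$ to $y$ whose segments avoid $z$. Put
\[
r_z=\tfrac14\min_j\big(d(z_{j-1},z)+d(z,z_j)-d(z_{j-1},z_j)\big)>0.
\]
The ball $B(z,r_z)$ is disjoint from all the sets $S_{r_z}(z_{j-1},z_j)$. If a bounded Lipschitz function $h$ vanishes outside this ball, Lemma~\ref{lm:local}(b) gives $Th(z_{j-1})=Th(z_j)$ for every $j$. Hence
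\begin{equation}\label{eq:middle}
\nu(h)=0.
\end{equation}

\smallskip
\emph{Step 3: exhaustion.}
For each $z\in M$, choose a Lipschitz function $\chi_z:M\to[0,1]$ that equals $1$ on $B(z,r_z/2)$ and vanishes outside $B(z,r_z)$. For a finite set $F\subset M$, let
\[
h_F=\prod_{z\in F}(1-\chi_z).
\]
Enumerating $F$ and telescoping, we can write $1-h_F=\sum_{z\in F}g_z$, where each $g_z$ is Lipschitz and $0\leq g_z\leq\chi_z$. By \eqref{eq:ends} and \eqref{eq:middle},
\begin{equation}\label{eq:exhaustion}
\abs{\nu(1)-\nu(h_F)}\leq6r.
\end{equation}

Order the finite subsets of $M$ by inclusion. By \eqref{eq:T}, the net $(Th_F)_F$ lies in $B_{\Lip_0(M)}$, so it has a cluster point $k$ for the topology of pointwise convergence. By (T1), $k(u)=k(v)$ for every denting pair. By (T2), $Th_F$ is constant on $B(z,r_z/4)$ as soon as $z\in F$, so $k$ is locally constant. Lemma~\ref{lm:constant} gives $k(x)=k(y)$. Thus $\nu(h_F)\to0$ along a subnet, and \eqref{eq:exhaustion} yields
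\[
\abs{f(x)-f(y)}=\abs{\nu(1)}\leq6r.
\]
Since $r>0$ was arbitrary, the proof is complete.
\end{proof}

\section{A remark about complex and vector-valued functions}\label{s:Vector}

For a real Banach space $X$, the space $\Lip_0(M,X^*)$ of $X^*$-valued Lipschitz maps vanishing at $0$ is the dual of the projective tensor product $\Free(M)\widehat\otimes_\pi X$. Theorem~\ref{thm:predual} extends to this setting by a smoothness argument in the spirit of Godefroy and Saphar \cite{GS}.

\begin{proposition}\label{prop:vector}
Suppose that the strongly exposed points of $B_X$ span a dense subspace of $X$, as happens when $X$ has the Radon--Nikod\'ym property. Then $\Free(M)\widehat\otimes_\pi X$ is the strongly unique predual of $\Lip_0(M,X^*)$.
\end{proposition}

\begin{proof}
Let $Y$ be a predual and let $\tau$ be the corresponding weak$^*$ topology. Let $\xi\in B_X$ be strongly exposed by a norm-one functional $e\in X^*$. By \v Smulyan's lemma, the norm of $X^*$ is Fr\'echet differentiable at $e$ with derivative $\xi$. Hence
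\[
\omega(t):=\sup\set{\norm{e+tb}-1: b\in B_{X^*},\ b(\xi)=0}=o(t)\qquad(t\to0^+).
\]
Define $Q:\Lip_0(M,X^*)\to\Lip_0(M)$ by $Qf(z)=f(z)(\xi)$. This is a contraction with the isometric right inverse $g\mapsto g\otimes e$, so it is a metric quotient map.

We claim that $\ker Q$ is $\tau$-closed. Let $a\in\ker Q$ and $g\in\Lip_0(M)$ have norm at most one. The difference quotients of $g\otimes e+ta$ have the form $se+tb$ with $\abs s\leq1$, $b\in B_{X^*}$ and $b(\xi)=0$. By convexity in $s$,
\[
\lipnorm{g\otimes e+ta}\leq1+\omega(t).
\]
This inequality persists when $a$ is replaced by any $k$ in the $\tau$-closure of the unit ball of $\ker Q$. Applying $Q$ and taking the supremum over $g$, we get $t\lipnorm{Qk}\leq\omega(t)$. So $Qk=0$, and the claim follows from the Krein--\v Smulian theorem.

Consequently $\set{\phi\in\Lip_0(M)^*:\phi\circ Q\in Y}$ is a predual of $\Lip_0(M)$. It equals $\Free(M)$ by Theorem~\ref{thm:predual}, which means that $\mu\otimes\xi\in Y$ for every $\mu\in\Free(M)$. The hypothesis on $X$ now gives $\Free(M)\widehat\otimes_\pi X\subset Y$. By the Hahn--Banach theorem, one predual cannot properly contain another.
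\end{proof}

\begin{corollary}
For every pointed metric space $M$, the complex Banach space $\Lip_0(M,\mathbb C)$ has a strongly unique predual.
\end{corollary}

\begin{proof}
The real parts of the functionals in a complex predual form a real predual, which determines the complex one. Apply Proposition~\ref{prop:vector} with $X$ the Euclidean plane.
\end{proof}

\end{document}
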